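\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,tcolorbox}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{exmp}[theo]{Example}
\newtheorem{ques}[theo]{Question}
\newtheorem{remks}[theo]{Remarks}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Cl}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\e}{\mathrm{e}}

\title{Sublogarithmic local computation: connected constraints and the gap above $\log^* n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A local computation algorithm reports the value of a solution at one vertex after inspecting a small part of the input graph. Brandt, Grunau, and Rozho\v{n} proved that a locally checkable problem with randomized probe complexity $o(\sqrt{\log n})$ can be solved deterministically with $O(\log^* n)$ probes. We extend this gap to $o(\log n)$ on forests, which is optimal, and to $o(\log n/\log\log n)$ on all graphs of bounded degree. Following an idea of Bernshteyn and Yu, we regard the choice of the algorithm's random input as a constraint satisfaction problem. We solve it with a new form of the method of conditional probabilities, which for a connected constraint on $s$ variables loses a factor of $2^{O(s)}$ on forests and $2^{O(s\log s)}$ in general, in place of $2^{O(s^2)}$.
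\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is \emph{local computation}: the study of algorithms that answer queries about a large combinatorial object without constructing it. The model was introduced in \cite{RTVX,ARVX}. It is closely related to Linial's $\mathsf{LOCAL}$ model \cite{Linial}, in which every vertex sees a ball around itself and the cost is the radius of the ball. In local computation the cost is the \emph{number} of inspected vertices. Much of our understanding of the $\mathsf{LOCAL}$ model comes from \emph{gap theorems}, which say that whole ranges of complexities never occur \cite{CKP,CP}. The analogous classification for local computation was begun by Rosenbaum and Suomela \cite{RS} and by Brandt, Grunau, and Rozho\v{n} \cite{BGR}. Our aim is to locate the upper end of the gap that starts at $\log^* n$.

Throughout, we fix an integer $\Delta\geq 2$ and a nonempty finite set $\Sigma$. Logarithms are in base $2$, $[n]=\{1,\ldots,n\}$, and $B(v,r)$ is the ball of radius $r$ around a vertex $v$. A set of vertices is \emph{connected} if it is nonempty and induces a connected subgraph.

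\begin{defn}[Networks and LCLs \cite{NS}]
A \textbf{network} is a graph of maximum degree at most $\Delta$ in which each vertex carries an input from $\Sigma$ and a linear ordering of its neighbors. Induced subgraphs of networks are again networks. A \textbf{locally checkable labeling problem}, or \textbf{LCL}, consists of a finite set of outputs, a radius $t$, and a list of allowed rooted networks with outputs. An assignment of outputs to the vertices of a network $G$ is a \textbf{solution} if for every $v$, the labeled network $G[B(v,t)]$ rooted at $v$ is isomorphic to one on the list.
\end{defn}

Below, $\Cl$ stands either for the class of all finite networks or for the class of those that are forests.

\begin{defn}[Local computation algorithms]\label{defn:LCA}
Let $G$ be a network with vertex set $[n]$. A \textbf{probe} of a name $i\in[n]$ returns the input of $i$ and the ordered list of its neighbors. A \textbf{randomized local computation algorithm}, or \textbf{LCA}, with $T$ probes draws a random \textbf{seed} $\omega$. Given $\omega$ and a query $v\in[n]$, it adaptively makes at most $T$ probes and returns an output for $v$. It \textbf{solves} an LCL on $\Cl$ at size $n$ if for every $G\in\Cl$ with vertex set $[n]$, the $n$ outputs form a solution with probability at least $2/3$.
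\end{defn}

This definition is generous: all queries share the seed, any name may be probed, and the error probability is constant. In particular it covers, up to a constant factor in $T$, the randomized $\mathsf{VOLUME}$ algorithms of \cite{RS}. Our conclusions will hold in a very restrictive model.

\begin{defn}[Local rules]
An \textbf{$\ell$-schedule} for $G$ is a map $\chi\colon V(G)\to[\Delta^{\ell+1}]$ that takes distinct values on distinct vertices at distance at most $\ell$. A \textbf{local rule} has two constants $\ell$ and $R$. Given an $\ell$-schedule, it labels each vertex $v$ according to the isomorphism type of $B(v,R)$ together with the schedule and the input data on it. An LCL is \textbf{locally solvable} on $\Cl$ if some local rule produces a solution for every $G\in\Cl$ and every $\ell$-schedule.
\end{defn}

A schedule is a proper coloring of a bounded degree graph with more colors than its maximum degree. Such colorings can be found deterministically in $O(\log^* n)$ $\mathsf{LOCAL}$ rounds \cite{Linial}, and also with $O(\log^* n)$ probes \cite{EMR}. Hence \emph{a locally solvable LCL has deterministic complexity $O(\log^* n)$ in both models}. Maximal independent set and $(\Delta+1)$-coloring are of this kind. The next problem is not.

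\begin{exmp}[Sinkless orientation]\label{exmp:sinkless}
Let $\Delta$ be a large constant. The task is to orient the edges so that each vertex of degree $\Delta$ has an outgoing edge. Even on trees, this takes $\Omega(\log n)$ deterministic $\mathsf{LOCAL}$ rounds \cite{BFH,CKP}. On the other hand, it is an instance of the Lov\'asz Local Lemma with a polynomial criterion, and all such instances have randomized LCAs with $O(\log n)$ probes \cite{BGR}.
\end{exmp}

Thus logarithmically many random probes can do more than any local rule. It is natural to ask whether fewer can.

\begin{ques}\label{ques:gap}
Is there an LCL whose randomized probe complexity is $o(\log n)$ but not $O(\log^* n)$?
\end{ques}

The speed-up theorems for the $\mathsf{LOCAL}$ model \cite{CKP,CP} exclude examples with $o(\log\log n)$ probes. The strongest earlier result known to us, for forests as well as for general graphs, is the following.

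\begin{theo}[Brandt--Grunau--Rozho\v{n} \cite{BGR}]\label{theo:BGR}
An LCL that has a randomized LCA with $o(\sqrt{\log n})$ probes has a deterministic LCA with $O(\log^* n)$ probes.
\end{theo}

The same paper proves an $\Omega(\log n)$ lower bound for sinkless orientation. That argument relies on round elimination for this particular problem, and leaves the range between $\sqrt{\log n}$ and $\log n$ open for other LCLs. We settle Question~\ref{ques:gap} for forests.

\begin{tcolorbox}
\begin{theo}\label{theo:forests}
For every LCL, one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item It is locally solvable on forests. In particular, it has a deterministic LCA with $O(\log^* n)$ probes on forests.
\item There is $c>0$ such that for all large $n$, every randomized LCA solving it on forests at size $n$ needs more than $c\log n$ probes.
\end{enumerate}
\end{theo}
\end{tcolorbox}

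By Example~\ref{exmp:sinkless}, the bound $c\log n$ has the right order of magnitude. For arbitrary graphs we come within a factor of $\log\log n$ of the same statement.

\begin{tcolorbox}
\begin{theo}\label{theo:general}
For every LCL, one of the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item It is locally solvable on all networks. In particular, it has a deterministic LCA with $O(\log^* n)$ probes.
\item There is $c>0$ such that for all large $n$, every randomized LCA solving it on all networks at size $n$ needs more than $c\log n/\log\log n$ probes.
\end{enumerate}
\end{theo}
\end{tcolorbox}

We do not know whether the factor $\log\log n$ can be removed. For graphs with cycles, Question~\ref{ques:gap} therefore remains open in that narrow range.

Theorem~\ref{theo:BGR} is proved by a union bound over all graphs with identifiers, in the manner of \cite{CKP}. We take instead the route by which Bernshteyn and Yu \cite{BY} obtained their Borel Local Lemma. They leave the randomized algorithm untouched and view the search for a good random input as a new constraint satisfaction problem. They then boost its probabilities by increasing a free parameter, and solve it by the method of conditional probabilities. For us the random input is an assignment of names to the vertices, and the free parameter is the size $n$ that is reported to the algorithm, as in \cite{CP}.

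There is one serious difference. In \cite{BY} the probabilities tend to $0$ while the constraints keep their size, so a very weak Local Lemma is enough. Here the constraints grow with $n$. They have $k=O(T)$ variables and probability $n^{-\Omega(1)}$, and each variable lies in $2^{O(k)}$ of them. The usual method of conditional probabilities \cite{AS,FG,GHK} can lose this factor at each of the $k$ variables of a constraint. It thus needs probabilities of order $2^{-Ck^2}$, which brings us back to $\sqrt{\log n}$. To go further we use the fact that the constraints are \emph{connected}.

\begin{defn}[Connected CSPs]
Let $G$ be a possibly infinite graph of maximum degree at most $\Delta$, let $\Lambda$ be a nonempty finite set, and let $k\geq1$. A \textbf{connected CSP} of order $k$ on $G$ assigns a set $\Bad(S)\subseteq\Lambda^S$ to each connected set $S$ with $|S|\leq k$. A \textbf{solution} is a map $f\colon V(G)\to\Lambda$ with $f|_S\notin\Bad(S)$ for all such $S$. We write $\P$ for the uniform measure on $\Lambda^S$.
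\end{defn}

\begin{tcolorbox}
\begin{theo}\label{theo:LLL}
Connected CSPs of order $k$ are solved by a local rule, with $\ell$ and $R$ depending only on $\Delta$ and $k$, under either of the following assumptions:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\P[\Bad(S)]<(18\Delta)^{-(\Delta+1)|S|\log(2|S|)}$ for all $S$; or
\item $G$ is a forest and $\P[\Bad(S)]<(72\Delta^2)^{-|S|}$ for all $S$.
\end{enumerate}
\end{theo}
\end{tcolorbox}

A bounded degree Borel graph has a Borel $\ell$-schedule \cite[Prop.~4.6]{KST}. A local rule distinguishes only finitely many types of balls, so it turns Borel data into Borel outputs; cf.\ \cite{Ber}. This gives a Borel Local Lemma with no assumption on the growth of the graph.

\begin{corl}
A Borel connected CSP of finite order on a Borel graph of maximum degree at most $\Delta$ has a Borel solution if it satisfies \textup{(a)} or \textup{(b)}.
\end{corl}

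To prove Theorem~\ref{theo:LLL}, we record the growth of the conditional probabilities in weights that are shared among the variables. Each weight is at most $1$, so a constraint pays for it only once, however many variables have changed it. The mechanism is set up in \S\S\ref{subsec:schemes}--\ref{subsec:rebalance} and applied in \S\S\ref{subsec:pieces} and \ref{subsec:layers}. Theorems~\ref{theo:forests} and \ref{theo:general} are deduced in \S\ref{sec:LCA}.

\section{Conditional probabilities with shared weights}\label{sec:weights}

In this section we fix a connected CSP of order $k$ on a graph $G$ and a $6k$-schedule $\chi$. All connected sets considered have at most $k$ vertices. Since $\chi$ is injective on each such set $S$, we may use it to break ties, so that any choice associated with $S$ depends only on $G[S]$ and $\chi|_S$.

We need a standard count. Explore a connected set of size $j$ by breadth-first search from a given vertex $v$, and record which of the $\Delta j$ slots for neighbors lead to new vertices. The record determines the set, so there are at most $\binom{\Delta j}{j-1}\leq(\e\Delta)^j$ such sets. Consequently,
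\begin{equation}\label{eq:count}
\sum_{S\ni v}(9\Delta)^{-|S|}\,\leq\,\sum_{j\geq1}(\e/9)^j\,<\,\frac12 .
\end{equation}

\subsection{Routing schemes}\label{subsec:schemes}

The weights will live on the arcs of an auxiliary digraph. We call its vertices \emph{nodes}. An \emph{out-tree} has all arcs directed away from its root, and an \emph{in-tree} has all arcs directed toward it.

\begin{defn}[Routing schemes]
A \textbf{routing scheme} consists of the following data.
\begin{itemize}
\item A locally finite digraph whose nodes include the vertices of $G$. Each node has a nonempty \textbf{footprint} contained in $V(G)$.
\item A set of nodes called \textbf{tickets}. A ticket $c$ has one incoming arc and no outgoing arcs, and its footprint is a connected set $S_c$. It comes with a finite set of arcs $A_c$, its \textbf{route}, forming an in-tree with root $c$ that includes the arc entering $c$.
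\item For each $u\in V(G)$, a finite set $A^u$ of \textbf{$u$-active} arcs, forming an out-tree with root $u$.
\end{itemize}
We require three properties.
\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} If $u\in S_c$, then $A_c\cap A^u$ contains an arc leaving $u$.
\item\label{R2} If an arc $x\to y$ is in $A_c\cap A^u$ and $y\neq c$, then the arc of $A_c$ leaving $y$ is in $A^u$.
\item\label{R3} All nodes of $A^u$ have their footprints in $B(u,3k)$. The tree $A^u$ and the sets $A_c\cap A^u$ are determined by this ball and the schedule on it.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lemma:segment}
If a ticket $c$ is not a node of $A^u$, then $A_c\cap A^u=\varnothing$ and $u\notin S_c$. Otherwise $A_c\cap A^u$ is a directed path from some node $s(c)$ to $c$, and $s(c)=u$ whenever $u\in S_c$.
\end{lemma}
\begin{proof}
By \ref{R2}, each arc of $A_c\cap A^u$ begins a path in $A_c\cap A^u$ that ends at $c$. Together with \ref{R1}, this gives the first statement. If $c$ is a node of $A^u$, then the arc entering $c$ lies in $A_c\cap A^u$. Since $A^u$ is an out-tree, all its paths ending at $c$ are terminal segments of the path from $u$ to $c$. Hence so is their union $A_c\cap A^u$. If $u\in S_c$, this segment starts at $u$ by \ref{R1}.
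\end{proof}

\subsection{Weightings and the labeling process}\label{subsec:process}

A \textbf{weighting} $\alpha$ assigns positive numbers to the arcs so that the weights of the arcs leaving any node sum to at most $1$. The weight of a ticket is
\[
\alpha(c)\,=\,\prod_{a\in A_c}\alpha(a).
\]
Let $C_u$ be the finite set of tickets $c$ with $u\in S_c$. The next lemma says that the weights of these tickets can be multiplied by any factors with a suitable average, at no cost to the other tickets.

\begin{lemma}[Rebalancing]\label{lemma:rebalance}
For every vertex $u$ and weighting $\alpha$ there are numbers $m(c)\geq0$, $c\in C_u$, with the following property. If $r\colon C_u\to(0,\infty)$ satisfies
\begin{equation}\label{eq:average}
\sum_{c\in C_u}m(c)\,(r(c)-1)\,\leq\,0,
\end{equation}
then there is a weighting $\alpha'$, equal to $\alpha$ outside $A^u$, such that
\[
\alpha'(c)\geq r(c)\,\alpha(c)\ \text{ for } c\in C_u
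\qquad\text{and}\qquad
\alpha'(c)=\alpha(c)\ \text{ for all other tickets.}
\]
Moreover, $m$ depends only on $\alpha|_{A^u}$ and the data in \ref{R3}, and $\alpha'|_{A^u}$ depends only on these and $r$.
\end{lemma}

The proof is given in \S\ref{subsec:rebalance}. We first use the lemma to label the vertices. For a partial labeling $f$, let $\P[\Bad(S)\mid f]$ be the probability that $\Bad(S)$ occurs when the unlabeled vertices of $S$ receive independent uniform labels.

\begin{lemma}\label{lemma:process}
Fix a routing scheme and a weighting $\alpha_0$ such that, for each $u$, the restriction $\alpha_0|_{A^u}$ is determined by $B(u,3k)$ and the schedule on it. Then a local rule produces a labeling $f\colon V(G)\to\Lambda$ for which there is a weighting $\alpha$ with
\begin{equation}\label{eq:final}
2^{|S_c|}\,\P[\Bad(S_c)]\,\frac{\alpha(c)}{\alpha_0(c)}\,\geq\,1
\qquad\text{for every ticket $c$ such that } f|_{S_c}\in\Bad(S_c).
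\end{equation}
The constants of the rule depend only on $\Delta$ and $k$.
\end{lemma}
\begin{proof}
We start with $f=\varnothing$ and $\alpha=\alpha_0$, and maintain for every ticket $c$ the inequality
\begin{equation}\label{eq:invariant}
\P[\Bad(S_c)\mid f]\,\leq\,2^{|S_c\cap\dom(f)|}\,\P[\Bad(S_c)]\,\frac{\alpha(c)}{\alpha_0(c)} .
\end{equation}
Once $f$ is defined everywhere, \eqref{eq:invariant} implies \eqref{eq:final}.

The \emph{step} at an unlabeled vertex $u$ is as follows. For $\lambda\in\Lambda$, let $f_\lambda$ extend $f$ by $u\mapsto\lambda$. For $c\in C_u$, put
\[
r_\lambda(c)\,=\,\frac12\left(1+\frac{\P[\Bad(S_c)\mid f_\lambda]}{\P[\Bad(S_c)\mid f]}\right),
\]
with $r_\lambda(c)=1$ if the denominator is $0$. Then $r_\lambda(c)>0$, the average of $r_\lambda(c)$ over $\lambda$ is $1$, and
\begin{equation}\label{eq:ratio}
\P[\Bad(S_c)\mid f_\lambda]\,\leq\,2\,r_\lambda(c)\,\P[\Bad(S_c)\mid f].
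\end{equation}
Take $m$ from Lemma~\ref{lemma:rebalance}. As $m$ does not depend on $\lambda$, the left side of \eqref{eq:average} for $r=r_\lambda$ has average $0$. Choose the first $\lambda$, in a fixed ordering of $\Lambda$, for which \eqref{eq:average} holds. Replace $f$ by $f_\lambda$ and $\alpha$ by $\alpha'$. For $c\in C_u$, inequality \eqref{eq:invariant} survives by \eqref{eq:ratio}. For the other tickets neither side of it changes.

In round $j=1,\ldots,\Delta^{6k+1}$, we perform the steps at all vertices of $\chi^{-1}(j)$ at once. These vertices are more than $6k$ apart, so their active trees have no common nodes by \ref{R3}. Thus the steps of a round change arcs leaving different nodes, and by Lemma~\ref{lemma:segment} each ticket is affected by at most one of them. Hence $\alpha$ remains a weighting and \eqref{eq:invariant} holds after each round.

Finally, the step at $u$ uses only the input in $B(u,3k)$ and the results of earlier steps at distance at most $6k$. By induction, a step in round $j$ is determined by the input in $B(u,6kj)$.
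\end{proof}

\subsection{A harmonic function: Proof of Lemma~\ref{lemma:rebalance}}\label{subsec:rebalance}

We apply a Doob transform to a finite Markov chain on the nodes of $A^u$. The transitions are these.
\begin{itemize}
\item From a node with outgoing $u$-active arcs, follow one of them, chosen with probability proportional to its weight.
\item From a ticket $c\notin C_u$, jump back to the node $s(c)$ of Lemma~\ref{lemma:segment}.
\item All remaining nodes, including the tickets in $C_u$, are absorbing.
\end{itemize}
For a node $x$ and $c\in C_u$, let $\pi_x(c)$ be the probability that the chain started at $x$ is absorbed at $c$. Set $m(c)=\pi_u(c)$. Given $r$, define
\[
h(x)\,=\,1+\sum_{c\in C_u}\pi_x(c)\,(r(c)-1).
\]
Since $\sum_c\pi_x(c)\leq1$, the number $h(x)$ is a convex combination of $1$ and the values of $r$, so it is positive. Condition \eqref{eq:average} says that $h(u)\leq1$. Conditioning on the first transition gives
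\begin{align}
h(c)&=r(c)&&\text{for } c\in C_u,\label{eq:h1}\\
h(c)&=h(s(c))&&\text{for the other tickets $c$ of $A^u$},\label{eq:h2}\\
\sum_{(x\to y)\in A^u}\alpha(x\to y)\,h(y)&=h(x)\sum_{(x\to y)\in A^u}\alpha(x\to y)&&\text{for every node $x$ of $A^u$}.\label{eq:h3}
\end{align}
For $(x\to y)\in A^u$, put
\[
\alpha'(x\to y)\,=\,\alpha(x\to y)\,\frac{h(y)}{h(x)},
\]
and leave all other weights alone. By \eqref{eq:h3}, the total weight leaving each node is unchanged, so $\alpha'$ is a weighting. A ticket outside $A^u$ keeps its weight by Lemma~\ref{lemma:segment}. For a ticket $c$ of $A^u$, the factors telescope along the path $A_c\cap A^u$, and
\[
\frac{\alpha'(c)}{\alpha(c)}\,=\,\frac{h(c)}{h(s(c))}.
\]
If $c\notin C_u$, this equals $1$ by \eqref{eq:h2}. If $c\in C_u$, it equals $r(c)/h(u)\geq r(c)$ by \eqref{eq:h1}. The construction uses only the permitted data. \qed

\subsection{Nested pieces: Proof of Theorem~\ref{theo:LLL}(a)}\label{subsec:pieces}

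For each connected set $P$ with $|P|\geq2$, choose a spanning tree of $G[P]$ and a centroid $z$ of that tree. The \emph{parts} of $P$ are $\{z\}$ and the components of the tree with $z$ deleted. They partition $P$ into at most $\Delta+1$ connected sets, each of size at most $|P|/2$. The \emph{pieces} of a connected set $S$ are $S$ itself, its parts, their parts, and so on down to singletons.

The nodes of our scheme are the connected sets, with $\{u\}$ identified with $u$, and one ticket $\overline S$ for each connected set $S$. Both $S$ and $\overline S$ have footprint $S$. There is an arc $P\to P'$ whenever $P$ is a part of $P'$, and an arc $S\to\overline S$ for each $S$. The route of $\overline S$ consists of $S\to\overline S$ and all arcs entering the pieces of $S$. An arc is $u$-active if its tail contains $u$.

Every connected set $P'\ni u$ other than $\{u\}$ has exactly one part containing $u$. Hence the $u$-active arcs form an out-tree with root $u$. Property \ref{R1} holds because $\{u\}$ is a piece of every $S\ni u$. Property \ref{R2} holds because sets grow along arcs, and \ref{R3} is clear. Define
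\[
\alpha_0(P\to P')=(9\Delta)^{-|P'|}\qquad\text{and}\qquad\alpha_0(S\to\overline S)=(9\Delta)^{-|S|}.
\]
The arcs leaving $P$ correspond to distinct connected supersets of $P$, so $\alpha_0$ is a weighting by \eqref{eq:count}.

Let $s=|S|$. The pieces of $S$ at depth $j$ are disjoint and have size at most $s/2^j$. So pieces with two or more vertices occur at no more than $\log s$ depths. Each of them is entered by at most $\Delta+1$ arcs, whence
\[
\alpha_0(\overline S)\,\geq\,(9\Delta)^{-s-(\Delta+1)s\log s}.
\]
Take $f$ and $\alpha$ from Lemma~\ref{lemma:process}. If $f|_S\in\Bad(S)$, then \eqref{eq:final} and $\alpha(\overline S)\leq1$ give
\[
\P[\Bad(S)]\,\geq\,2^{-s}\alpha_0(\overline S)\,\geq\,(18\Delta)^{-(\Delta+1)s\log(2s)},
\]
contrary to (a). Thus $f$ is a solution. \qed

\subsection{Layers and shifts: Proof of Theorem~\ref{theo:LLL}(b)}\label{subsec:layers}

Now let $G$ be a forest. The previous scheme pays for a set $S$ once at each of $\log|S|$ scales. Here we route $S$ along its own edges, paying once for each edge. To keep the active trees finite we arrange the nodes in layers. Naming a layer would cost a factor of about $k$ for each variable, and we avoid this by averaging over shifts of the layers.

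Choose a root $\rho(S)$ in each connected set $S$. The nodes are
\begin{itemize}
\item the vertices $v$ and the \emph{pairs} $(v,i)$ with $0\leq i\leq2k-2$, all with footprint $\{v\}$;
\item the tickets $(S,j)$ with $0\leq j<k$, with footprint $S$.
\end{itemize}
There are three kinds of arcs, listed here with their initial weights:
\[
\begin{array}{lll}
v\to(v,i), & & \alpha_0=1/(2k);\\[2pt]
(v,i)\to(v',i-1), & \text{where $v'$ is a neighbor of $v$ and $i\geq1$,}\quad & \alpha_0=1/(2\Delta);\\[2pt]
(\rho(S),j)\to(S,j), & & \alpha_0=(9\Delta)^{-|S|}.
\end{array}
\]
By \eqref{eq:count}, $\alpha_0$ is a weighting.

Given a ticket $(S,j)$, write $i_v=j+\dist(v,\rho(S))$ for $v\in S$. Its route consists of the following arcs:
\begin{itemize}
\item $v\to(v,i_v)$ for each $v\in S$;
\item $(v,i_v)\to(v',i_v-1)$ for each $v\in S\setminus\{\rho(S)\}$, where $v'$ is the neighbor of $v$ toward $\rho(S)$;
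\item $(\rho(S),j)\to(S,j)$.
\end{itemize}
Since $G$ is a forest, $v'\in S$ and $i_{v'}=i_v-1$, so the route is an in-tree.

Fix a vertex $u$. Call a pair $(v,i)$ \emph{active} if $i+\dist(u,v)\leq2k-2$. The $u$-active arcs are
\begin{itemize}
\item all arcs leaving $u$;
\item the arcs $(v,i)\to(v',i-1)$ with $(v,i)$ active and $\dist(u,v')=\dist(u,v)+1$;
\item all arcs from active pairs to tickets.
\end{itemize}
The head of a $u$-active arc is an active pair or a ticket. An active pair $(v,i)$ is entered by exactly one $u$-active arc. This arc comes from $u$ if $v=u$. Otherwise it comes from $(v^-,i+1)$, where $v^-$ is the unique neighbor of $v$ closer to $u$. So the $u$-active arcs form a finite out-tree. Their footprints lie within distance $(2k-2)+(k-1)$ of $u$, which gives \ref{R3}, and \ref{R1} is immediate.

To check \ref{R2}, suppose that the route of $(S,j)$ enters $(v,i)$ by a $u$-active arc. If the route goes next to the ticket, that arc is $u$-active. Otherwise it goes to $(v',i-1)$, where $v'$ is closer to $\rho(S)$ than $v$. If $v=u$, then $v'$ is farther from $u$ than $v$. If $v\neq u$, then the route came from $(v^-,i+1)$, so $v^-$ is farther from $\rho(S)$ than $v$. Thus $v'\neq v^-$, and again $v'$ is farther from $u$ than $v$. In both cases the next arc is $u$-active.

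Take $f$ and $\alpha$ from Lemma~\ref{lemma:process}. Suppose that $f|_S\in\Bad(S)$, and let $s=|S|$. For each $v\in S$, the $k$ tickets $(S,j)$ use $k$ different arcs leaving $v$. The weights of these arcs sum to at most $1$, so by the AM--GM inequality their product is at most $k^{-k}$. All other weights are at most $1$. Therefore
\[
\prod_{j=0}^{k-1}\alpha\big((S,j)\big)\,\leq\,k^{-ks},
\]
and some ticket $c=(S,j)$ has $\alpha(c)\leq k^{-s}$. On the other hand,
\[
\alpha_0(c)\,\geq\,(2k)^{-s}\,(2\Delta)^{-s}\,(9\Delta)^{-s}\,=\,k^{-s}\,(36\Delta^2)^{-s}.
\]
Now \eqref{eq:final} yields $\P[\Bad(S)]\geq(72\Delta^2)^{-s}$, contrary to (b). Thus $f$ is a solution. \qed

\section{Derandomizing local computation algorithms}\label{sec:LCA}

\subsection{Preliminaries}\label{subsec:simulation}

Fix an LCL of radius $t$, and a randomized LCA with $T$ probes that solves it on $\Cl$ at one size $n$. For each seed and query the algorithm is a decision tree of depth at most $T$. We extend these trees arbitrarily to sequences of answers that no network would give. Fix also a default input $\sigma_0\in\Sigma$.

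We shall run this algorithm on networks of any size. Let $G$ be a network and let $f\colon V(G)\to[n]$ be a \textbf{naming}, which need not be injective. The \textbf{simulation} at a vertex $v$ with seed $\omega$ runs the algorithm on the query $f(v)$ and keeps a list of \emph{discovered} vertices, initially just $v$. A probe of a name $i$ is answered as follows.
\begin{itemize}
\item If some discovered vertex has name $i$, let $u$ be the first such vertex on the list. Return the input of $u$ and the ordered list of the names of its neighbors. Append those neighbors that are new to the list of discovered vertices, in order.
\item Otherwise, answer as if $i$ were an isolated vertex with input $\sigma_0$.
\end{itemize}
The discovered vertices form a connected set of size at most $1+\Delta T$. The simulation at $v$ is unchanged if $G$ is replaced by any induced subnetwork containing that set.

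We say that $f$ is \textbf{$\omega$-good} for $G$ if the outputs of the simulations at all vertices form a solution on $G$. Put
\[
b=\Delta^{t+1}\qquad\text{and}\qquad k=b\,(1+\Delta T).
\]
Goodness can be verified on small connected sets.

\begin{lemma}\label{lemma:local}
If $f|_S$ is $\omega$-good for $G[S]$ for every connected set $S$ with $|S|\leq k$, then $f$ is $\omega$-good for $G$.
\end{lemma}
\begin{proof}
Given $v$, let $S$ be the set of all vertices discovered by the simulations at the vertices of $B(v,t)$. Then $S$ is connected, it contains $B(v,t)$, and $|S|\leq k$ because $|B(v,t)|\leq b$. The ball of radius $t$ around $v$ is the same in $G$ and in $G[S]$, and so are the outputs on it. Since this labeled ball is allowed in $G[S]$, it is allowed in $G$.
\end{proof}

Let $\tau(k)$ be the number of isomorphism types of connected networks in $\Cl$ with at most $k$ vertices. A network on $[s]$ is described by the inputs and the lists of neighbors. For trees one may instead give the shape, which is one of at most $4^s$, followed by the inputs and orderings. Hence
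\begin{equation}\label{eq:types}
\tau(k)\,\leq\,k\,\big(|\Sigma|\,(k+1)^\Delta\big)^k\ \text{ in general,}
\qquad
\tau(k)\,\leq\,k\,\big(4\,|\Sigma|\,\Delta!\big)^k\ \text{ for forests.}
\end{equation}

\subsection{Boosting the probability}\label{subsec:boost}

The next lemma fixes the seed so that a random naming is very likely to be good on every small network. Hiding a small network among random names, so that distant probes become useless, is an idea of G\"o\"os, Hirvonen, Levi, Medina, and Suomela \cite{GHLMS}.

\begin{lemma}\label{lemma:boost}
Let $M\geq1$ be an integer with $M\,k\,\tau(k)\leq n^{1/4}$, and assume that $T+1\leq\sqrt n/6$. Then there is a seed $\omega$ such that for every connected $H\in\Cl$ with at most $k$ vertices, a uniformly random naming of $H$ fails to be $\omega$-good with probability less than $1/M$.
\end{lemma}
\begin{proof}
Let $H^*$ be the disjoint union of $M$ copies of each of the $\tau(k)$ types of $H$. It has $N\leq n^{1/4}$ vertices. Choose a seed $\omega$ and, independently, a uniformly random naming $f$ of $H^*$. Let $E$ be the event that $f$ is injective and that no simulation on $H^*$ probes the name of a vertex it has not yet discovered.

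Consider one probe of one simulation. Condition on $\omega$ and on the run so far, including the discovered vertices and their names. The names of the other vertices are still independent and uniform. So the probe hits one of them with probability at most $N/n$. There are at most $NT$ probes in all, and therefore
\[
\P[\text{not }E]\,\leq\,\frac{N^2}{n}+NT\cdot\frac Nn\,\leq\,\frac{T+1}{\sqrt n}\,\leq\,\frac16 .
\]

For injective $f$, let $H_f\in\Cl$ be the network on $[n]$ formed by the image of $H^*$ together with isolated vertices with input $\sigma_0$. For each such $f$, the algorithm fails on $H_f$ with probability at most $1/3$ over $\omega$. On the event $E$, the simulation at any $v\in V(H^*)$ receives the same answers as the true run on $H_f$ with query $f(v)$. It follows that $f$ is $\omega$-good for $H^*$ with probability at least $1-1/3-1/6=1/2$.

Fix a seed $\omega$ for which this probability, now over $f$ alone, is at least $1/2$. Let $q_H$ be the probability that a random naming of $H$ is not $\omega$-good. The components of $H^*$ behave independently, so
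\[
\prod_H(1-q_H)^M\,\geq\,\frac12 .
\]
In particular $\e^{-Mq_H}\geq1/2$ for each $H$, that is, $q_H\leq(\ln2)/M<1/M$.
\end{proof}

\subsection{Proof of Theorems~\ref{theo:forests} and \ref{theo:general}}\label{subsec:final}

We treat the two theorems together. Define
\[
\begin{array}{lll}
L(k)=k, & g(n)=\log n & \text{if $\Cl$ is the class of forests,}\\[2pt]
L(k)=k\log(2k),\quad & g(n)=\log n/\log\log n\quad & \text{if $\Cl$ is the class of all networks.}
\end{array}
\]
By \eqref{eq:types}, there is a constant $K\geq1$, depending only on $\Delta$ and $\Sigma$, such that for all $k\geq1$:
\begin{itemize}
\item $k\,\tau(k)\leq2^{KL(k)}$;
\item the bound $\P[\Bad(S)]<2^{-KL(k)}$ for all $S$ with $|S|\leq k$ implies assumption (b) of Theorem~\ref{theo:LLL} in the first case, and assumption (a) in the second.
\end{itemize}
Set $c=1/(20Kb\Delta)$. Suppose that alternative (ii) fails for this $c$. Then for arbitrarily large $n$, the problem is solved on $\Cl$ at size $n$ by a randomized LCA with $T\leq c\,g(n)$ probes. We show that it is locally solvable.

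For large $n$ we have $k=b(1+\Delta T)\leq2b\Delta c\,g(n)$, and in the second case also $\log(2k)\leq\log\log n$. In both cases,
\[
KL(k)\,\leq\,2Kb\Delta c\,\log n\,=\,\tfrac1{10}\log n .
\]
Let $M=\lceil2^{KL(k)}\rceil$. Then $M\,k\,\tau(k)\leq2n^{1/5}$, so the hypotheses of Lemma~\ref{lemma:boost} hold once $n$ is large enough. Fix one such $n$, the corresponding algorithm, and the seed $\omega$ given by that lemma. From now on $n$, $T$, $k$, and $\omega$ are constants.

Let $G\in\Cl$ be a network of any size. Define a connected CSP of order $k$ on $G$, with $\Lambda=[n]$, by
\[
\Bad(S)\,=\,\big\{\varphi\colon S\to[n]\ :\ \varphi\text{ is not $\omega$-good for }G[S]\big\}.
\]
The set $\Bad(S)$ depends only on the network $G[S]$, which belongs to $\Cl$. By Lemma~\ref{lemma:boost},
\[
\P[\Bad(S)]\,<\,\frac1M\,\leq\,2^{-KL(k)}.
\]
Theorem~\ref{theo:LLL} therefore provides a local rule that finds a solution $f$ to this CSP. By Lemma~\ref{lemma:local}, $f$ is $\omega$-good for $G$, so the simulations with naming $f$ and seed $\omega$ solve the LCL. The simulation at $v$ reads only the network and the names in $B(v,T)$. Composing it with the rule for $f$ gives a local rule for the LCL, which is alternative (i). \qed

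\begin{thebibliography}{GHLMS16}

\bibitem[ARVX12]{ARVX} N.~Alon, R.~Rubinfeld, S.~Vardi, and N.~Xie, \emph{Space-efficient local computation algorithms}, Proc.\ SODA (2012).

\bibitem[AS16]{AS} N.~Alon and J.~H.~Spencer, \emph{The Probabilistic Method}, 4th ed., Wiley, 2016.

\bibitem[Ber23]{Ber} A.~Bernshteyn, \emph{Distributed algorithms, the Lov\'asz Local Lemma, and descriptive combinatorics}, Invent.\ Math.\ \textbf{233} (2023).

\bibitem[BY24]{BY} A.~Bernshteyn and J.~Yu, \emph{Borel Local Lemma: arbitrary random variables and limited exponential growth}, arXiv preprint (2024).

\bibitem[BFH+16]{BFH} S.~Brandt, O.~Fischer, J.~Hirvonen, B.~Keller, T.~Lempi\"ainen, J.~Rybicki, J.~Suomela, and J.~Uitto, \emph{A lower bound for the distributed Lov\'asz local lemma}, Proc.\ STOC (2016).

\bibitem[BGR21]{BGR} S.~Brandt, C.~Grunau, and V.~Rozho\v{n}, \emph{The randomized local computation complexity of the Lov\'asz local lemma}, Proc.\ PODC (2021); arXiv:2103.16251.

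\bibitem[CKP19]{CKP} Y.-J.~Chang, T.~Kopelowitz, and S.~Pettie, \emph{An exponential separation between randomized and deterministic complexity in the LOCAL model}, SIAM J.\ Comput.\ \textbf{48} (2019).

\bibitem[CP19]{CP} Y.-J.~Chang and S.~Pettie, \emph{A time hierarchy theorem for the LOCAL model}, SIAM J.\ Comput.\ \textbf{48} (2019).

\bibitem[EMR14]{EMR} G.~Even, M.~Medina, and D.~Ron, \emph{Deterministic stateless centralized local algorithms for bounded degree graphs}, Proc.\ ESA (2014).

\bibitem[FG17]{FG} M.~Fischer and M.~Ghaffari, \emph{Sublogarithmic distributed algorithms for Lov\'asz local lemma, and the complexity hierarchy}, Proc.\ DISC (2017).

\bibitem[GHK18]{GHK} M.~Ghaffari, D.~G.~Harris, and F.~Kuhn, \emph{On derandomizing local distributed algorithms}, Proc.\ FOCS (2018).

\bibitem[GHLMS16]{GHLMS} M.~G\"o\"os, J.~Hirvonen, R.~Levi, M.~Medina, and J.~Suomela, \emph{Non-local probes do not help with many graph problems}, Proc.\ DISC (2016).

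\bibitem[KST99]{KST} A.~S.~Kechris, S.~Solecki, and S.~Todorcevic, \emph{Borel chromatic numbers}, Adv.\ Math.\ \textbf{141} (1999).

\bibitem[Lin92]{Linial} N.~Linial, \emph{Locality in distributed graph algorithms}, SIAM J.\ Comput.\ \textbf{21} (1992).

\bibitem[NS95]{NS} M.~Naor and L.~Stockmeyer, \emph{What can be computed locally?}, SIAM J.\ Comput.\ \textbf{24} (1995).

\bibitem[RS20]{RS} W.~Rosenbaum and J.~Suomela, \emph{Seeing far vs.\ seeing wide: volume complexity of local graph problems}, Proc.\ PODC (2020).

\bibitem[RTVX11]{RTVX} R.~Rubinfeld, G.~Tamir, S.~Vardi, and N.~Xie, \emph{Fast local computation algorithms}, Proc.\ ICS (2011); arXiv:1104.1377.

\end{thebibliography}

\end{document}
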